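\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\eps}{\varepsilon}

\title{Glauber Dynamics for Exponential Random Graphs:\\ Critical Mixing Times and Cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bhamidi, Bresler and Sly showed that the Glauber dynamics of a ferromagnetic exponential random graph on $n$ vertices mixes in $\Theta(n^2\log n)$ updates at high temperature and needs exponentially many at low temperature. They left the critical parameters open. We determine the mixing time at every critical parameter of every two-parameter model, and at a large class of critical parameters of general models. At the critical point of the edge--triangle model there is cutoff after an explicit multiple of $n^{8/3}\log n$ updates, although the Curie--Weiss analogy predicts $n^3$ updates and no cutoff. On the rest of the critical curve the number of updates is of order $n^{5/2}$ or $e^{\Theta(\sqrt n)}$, with explicit constants, except at one point where it is of order $n^{8/3}$. We also prove cutoff throughout the high temperature phase. The proofs combine an expansion of the drift of the edge density, valid out of equilibrium, with a sharp spectral estimate for the local interaction matrix.
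\end{abstract}

\section{Introduction}

The edges of an observed network are rarely independent. In a friendship network, for example, two people with a common friend are more likely to be friends themselves. Exponential random graph models (ERGMs) describe such effects by using subgraph counts as sufficient statistics \cite{FS,CD}. Since their normalizing constants have no closed form, these models are usually simulated and fitted by running a Markov chain, and one needs to know how long the chain should run.

Let $N:=\binom n2$, and identify a graph on $[n]$ with a vector $x\in\{0,1\}^N$. Fix graphs $G_1,\dots,G_k$ without isolated vertices, where $G_i$ has $v_i$ vertices and $e_i$ edges, $e_1=1$, and $e_i\ge2$ for $i\ge2$. The \emph{ferromagnetic ERGM} with parameter $\beta\in\mathbb R\times[0,\infty)^{k-1}$ is the measure
\begin{equation}\label{model}
\mu(x)\ \propto\ e^{H(x)},\qquad H(x):=\sum_{i=1}^k\beta_i\,n^{2-v_i}\,\mathrm{inj}(G_i,x),
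\end{equation}
where $\mathrm{inj}$ counts injective homomorphisms. For a function $\psi$ on graphs and a pair $e$, let $\partial_e\psi$ be the value of $\psi$ at $x_e=1$ minus its value at $x_e=0$. In the \emph{Glauber dynamics}, each pair $e$ is updated at rate one, and is then present with probability
\[
P_e(x):=\sigma(\partial_eH(x)),\qquad \sigma(z):=\frac{e^z}{1+e^z}.
\]
One unit of time therefore corresponds to $N$ updates on average. Let $d(t)$ be the total variation distance to $\mu$ at time $t$, maximized over the initial graph, and let $\tmix(\eps):=\inf\{t:d(t)\le\eps\}$. There is \emph{cutoff at} $t_n$ if $\tmix(\eps)/t_n\to1$ for every $\eps\in(0,1)$.

The basic result on this chain is due to Bhamidi, Bresler and Sly \cite{BBS}. Put
\[
\Psi(p):=\sum_{i=1}^k2\beta_ie_ip^{e_i-1},\qquad \varphi(p):=\sigma(\Psi(p)).
\]
If $\varphi$ has a unique fixed point and $\varphi'<1$ there (high temperature), the mixing time is $\Theta(\log n)$ in our units. If $\varphi$ has two fixed points with $\varphi'<1$ (low temperature), it is $e^{\Omega(n)}$. The remaining parameters are called \emph{critical}, and are not treated in \cite{BBS}. Bresler, Nagaraj and Nichani \cite{BNN} later proved metastable mixing at low temperature, again under a non-degeneracy assumption.

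Much more is known in equilibrium. Central limit theorems away from criticality were obtained in \cite{BCM,FLSZ,W}, and the two-star model was analyzed at all temperatures in \cite{MX}. Critical fluctuations of the edge count have recently been studied by Liu, Shao, Shi and Xu \cite{LSSX} and by Miao and Zhao \cite{MZ}. To our knowledge, the critical mixing time has remained unknown even for the edge--triangle model, as has cutoff in the full high temperature phase.

The natural guide is the Curie--Weiss model on $N$ spins, which at criticality mixes in $\Theta(N^{3/2})$ updates without cutoff \cite{LLP,DLP} (see \cite{SMZ} for its tensor version). This suggests $n^3$ updates for \eqref{model}. We show that the truth is different.

\begin{itemize}
\item At every high temperature parameter there is cutoff, at an explicit time (Theorem \ref{thm:reg}).
\item When the unique fixed point is degenerate, an explicit correction of order $1/n$ to the drift moves it to a place where the drift is no longer flat. In the two-parameter models this produces cutoff after a multiple of $n^{8/3}\log n$ updates (Theorem \ref{thm:spec}).
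\item When $\varphi$ touches the diagonal at a second point, the sign of the same correction decides between cutoff at a polynomial time and stretched exponential mixing (Theorem \ref{thm:spin}). Both occur in the edge--triangle model (Corollary \ref{cor:tri}).
\end{itemize}

Our approach is to view \eqref{model} as a tensor Ising model on $N$ spins and to use two ideas from the thesis of Mukherjee \cite[Chapters 2 and 3]{M}, developed there with Son and Bhattacharya for parameter estimation. The first is to study a degenerate mean-field point through small perturbations of the field, which displace it by a fractional power of their size. Here the perturbation is generated by the graph itself. The second is to control a higher-order interaction by the spectrum of its \emph{local interaction matrix} $((\partial_e\partial_fH(x)))$ at typical configurations, instead of by its row sums. This is essential at the critical point of the edge--triangle model. The contraction to be detected there is of order $n^{-2/3}$. We can determine the relevant row sums only to within about $n^{-1/2}$, but the top of the spectrum to within about $n^{-1}$.

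Section \ref{sec:results} states the results. Section \ref{sec:main} derives them from four estimates, which are proved in Sections \ref{sec:drift}--\ref{sec:local}. Two standard tools are recorded in the Appendix.

\section{Statements of the Main Results}\label{sec:results}

\subsection{Classification of the Parameters}

Let $b(p):=\varphi(p)-p$ be the mean-field drift of the edge density. It is analytic, and $b(0)>0>b(1)$.

\begin{definition}\label{def:class}
The parameter $\beta$ is
\begin{enumerate}
\item \emph{regular}, if $b$ has exactly one zero $p_*$ in $[0,1]$, and this zero is simple;
\item \emph{special}, if $b$ has exactly one zero $p_*=q$, and its order $m$ exceeds one;
\item \emph{spinodal}, if $b$ has exactly two zeros, a simple zero $p_*$ and a zero $q$ of order $m\ge2$.
\end{enumerate}
\end{definition}

The regular points form the high temperature phase, and the other two classes are critical. The order $m$ is odd at special points and even at spinodal points.

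Let $W_i$ be the number of unordered pairs of adjacent edges of $G_i$, and $T_i$ its number of triangles. Define
\begin{gather*}
s(p):=p(1-p),\qquad w(p):=\sum_i\beta_iW_ip^{e_i-2},\qquad \tau(p):=\sum_i\beta_iT_ip^{e_i-3},\qquad a:=2sw,\\
\Psi_1(p):=-\sum_i2\beta_ie_i\Big(\binom{v_i}2-1\Big)p^{e_i-1}.
\end{gather*}
Since $W_i\le\binom{e_i}2$, we have $4w\le\Psi'$. In all three classes $\varphi'\le1$ at the zeros of $b$, and hence $a\le\frac12$ there. Near these zeros we can therefore define the \emph{drift correction}
\begin{equation}\label{g}
g:=s\Big[\Psi_1+\frac{aa'}{1-a}+6(\tau^2s^3)'\Big].
\end{equation}
Its equilibrium counterpart in the high temperature phase, the $1/n$ correction to the mean edge density, was computed by Fang, Liu, Su and Wang \cite{FLSW}. At special and spinodal points we write
\[
c:=\frac{|b^{(m)}(q)|}{m!},\qquad x_n:=\Big(\frac{|g(q)|}{c\,n}\Big)^{1/m}.
\]

\subsection{Asymptotics of the Mixing Time}

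\begin{thm}[Mixing at regular points]\label{thm:reg}
If $\beta$ is regular, there is cutoff at $\log n/(1-\varphi'(p_*))$.
\end{thm}

\begin{thm}[Mixing at special points]\label{thm:spec}
If $\beta$ is special and $g(q)\neq0$, there is cutoff at
\[
\frac{m-1}{2m^2}\cdot\frac{n\,x_n}{|g(q)|}\,\log n\ \asymp\ n^{1-1/m}\log n .
\]
\end{thm}

At a spinodal point the density may have to pass $q$ on its way to $p_*$, and the correction can help or obstruct this passage.

\begin{thm}[Mixing at spinodal points]\label{thm:spin}
Suppose that $\beta$ is spinodal. Put $\kappa:=g(q)\,\mathrm{sgn}(p_*-q)$ and fix $\eps\in(0,1)$.
\begin{enumerate}
\item[(1)] If $\kappa>0$, there is cutoff at $\displaystyle L_n:=\frac{2\pi}{m\sin(\pi/m)}\cdot\frac{n\,x_n}{\kappa}$.
\item[(2)] If $\kappa<0$, then $\displaystyle \log\tmix(\eps)\sim B_n:=\frac m{m+1}\cdot\frac{|\kappa|\,n\,x_n}{s(q)}$.
\item[(3)] If $\kappa=0$ and $m=2$, then $\tmix(\eps)=\Theta(n^{2/3})$.
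\end{enumerate}
\end{thm}

\subsection{Summarizing the Phase Diagram}

\begin{cor}\label{cor:two}
If $k=2$, every parameter outside the low temperature phase is covered by one of Theorems \ref{thm:reg}--\ref{thm:spin}.
\end{cor}

\begin{proof}
The zeros of $b$ are those of $\ell(p):=\Psi(p)-\log\frac p{1-p}$, with the same orders. The function
\[
s(p)\ell'(p)=2\beta_2e_2(e_2-1)p^{e_2-1}(1-p)-1
\]
has at most two zeros in $(0,1)$, counted with multiplicity, so $\ell$ has one or three. Three simple zeros mean low temperature. The other possibilities are a regular point, a spinodal point with $m=2$, and a special point with $m=3$. In the last case $q=1-1/e_2$. There $a'(q)=0$ and $\Psi_1(q)<0$. Also $(\tau^2s^3)'(q)\le0$, because $\tau^2s^3$ is a non-negative multiple of $p^{2e_2-3}(1-p)^3$. Hence $g(q)<0$.
\end{proof}

In the edge--triangle model, $H$ is $h$ times the number of edges plus $\alpha/n$ times the number of triangles. Thus $\Psi=h+\alpha p^2$, $\Psi_1=-2\alpha p^2$, $w=\alpha p/2$ and $\tau=\alpha/6$. The critical parameters form the curve
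\[
\alpha=\frac1{2q^2(1-q)},\qquad h=\log\frac q{1-q}-\frac1{2(1-q)},\qquad 0<q<1.
\]
On this curve $a(q)=\frac12$, and \eqref{g} gives $g(q)=Q(q)/(8q)$ with $Q(q):=1+5q-18q^2$. Moreover $b''(q)=(2-3q)/s(q)$. The point $q=\frac23$ is special, with $c=\frac94$. All other points are spinodal, with $\mathrm{sgn}(p_*-q)=\mathrm{sgn}(2-3q)$. Substitution gives the following.

\begin{cor}[The edge--triangle model]\label{cor:tri}
Let $q_0:=(5+\sqrt{97})/36$ and fix $\eps\in(0,1)$. Along the critical curve,
\[
\begin{array}{ll}
\displaystyle\tmix(\eps)\sim4\pi q\sqrt{\frac{(1-q)\,n}{(2-3q)Q(q)}}&\text{if }q<q_0\text{ or }q>\frac23,\\[14pt]
\tmix(\eps)=\Theta(n^{2/3})&\text{if }q=q_0,\\[6pt]
\displaystyle\log\tmix(\eps)\sim\frac{|Q(q)|^{3/2}\sqrt n}{24q^2\sqrt{(1-q)(2-3q)}}&\text{if }q_0<q<\frac23,\\[14pt]
\displaystyle\tmix(\eps)\sim\frac4{81}\Big(\frac{36}{11}\Big)^{2/3}n^{2/3}\log n\qquad&\text{if }q=\frac23,\text{ that is, }(\alpha,h)=(\frac{27}8,\log2-\frac32).
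\end{array}
\]
\end{cor}

\begin{rem}
For $k\ge3$ there can be more degenerate critical parameters, which fall outside Definition \ref{def:class} or have $m\ge3$ and $g(q)=0$. We do not treat these. Note also that $g$ is sensitive to changes of order $1/n$ in the coefficients of $H$. The normalization \eqref{model} is that of \cite{BBS}, and for the edge--triangle model it agrees with that of \cite{CD,BCM}.
\end{rem}

\section{Proofs of Theorems \ref{thm:reg}, \ref{thm:spec} and \ref{thm:spin}}\label{sec:main}

From now on $\beta$ satisfies the hypotheses of one of the three theorems, and $n$ is large. Fix a small $\delta>0$. Set $\gamma:=1/(3m)$ in the case of Theorem \ref{thm:spin}(2), and $\gamma:=(1-\delta)/2$ in all other cases. Put
\[
K:=n^{1-2\gamma}.
\]
Implicit constants may depend on the model, on the fixed patterns under discussion, and on $\delta$. The one exception is $O(\delta)$, whose constant is independent of $\delta$.

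The generator of the dynamics is
\[
\cL\psi=\sum_e(P_e-x_e)\,\partial_e\psi,
\]
and every pair flips at a rate between some $c_0>0$ and $1$. We construct the chains $X^x_t$ from all initial graphs $x$ using the same clocks and uniform variables. This coupling preserves inclusion, because $P_e$ is increasing. Write $X^+_t$ and $X_t^-$ for the chains started from the complete and the empty graph.

Let $\rho(x):=N^{-1}\sum_ex_e$ and $y_e:=x_e-\rho(x)$. A \emph{pattern} is a finite simple graph $R$ with a possibly empty list of \emph{roots}, such that no edge joins two roots and none of the other, \emph{free}, vertices is isolated. It has $r(R)$ free vertices and $e(R)$ edges. Given distinct labels $z$ in $[n]$ for the roots, let $\langle\cdot\rangle$ denote the average over injective maps $V(R)\to[n]$ extending $z$. Inside such an average we identify an edge with its image. The \emph{signed density} of $R$ is
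\[
D_R(z):=\langle y^R\rangle,\qquad y^R:=\prod_{e\in R}y_e,\qquad \|D_R\|:=\max_z|D_R(z)|\le1 .
\]
Extend $g$ to a smooth function on $[0,1]$ and put $b_n:=b+g/n$.

\begin{prop}\label{prop:drift}
Fix a finite list of patterns, each with at least one edge. With probability $1-O(e^{-K})$, the following hold at $X_t^\pm$ for all $t\le e^K$.
\begin{enumerate}
\item[(1)] For $R$ in the list, $\|D_R\|\lesssim n^{-\gamma}$. If $R$ has no roots, then $|D_R|\lesssim n^{-1}$. Moreover, $\max_e|P_e-\varphi(\rho)|\lesssim n^{-\gamma}$.
\item[(2)] $\cL\rho=b(\rho)+O(n^{-1})$. At special and spinodal points, $\cL\rho=b_n(\rho)+O(n^{-1-\gamma})$ whenever $|\rho-q|\le n^{-1/(2m)}$.
\end{enumerate}
\end{prop}

If $p_*$ is a simple zero, put $p_n:=p_*$, $\ell_n:=1$ and $\lambda_n:=1-\varphi'(p_*)$. At a special point,
\[
n\,b_n(q+x_nz)\to g(q)-|g(q)|z^m
\]
locally uniformly in $z$, together with derivatives. Hence $b_n$ has a zero $p_n$ with $p_n-q\sim x_n\,\mathrm{sgn}\,g(q)$, and we put $\ell_n:=x_n$ and $\lambda_n:=mcx_n^{m-1}$. In all cases
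\begin{equation}\label{slope}
b'(p),\ b_n'(p)=-(1+O(\delta))\lambda_n\qquad\text{for }|p-p_n|\le2\delta\ell_n .
\end{equation}
Define
\[
\Delta_n:=\frac1n\sqrt{\frac K{\lambda_n}},\qquad t_n:=\frac{\log(n\ell_n\sqrt{\lambda_n})}{\lambda_n}.
\]
Then $\Delta_n=o(\ell_n)$, and $t_n$ is asymptotic to the times in Theorems \ref{thm:reg} and \ref{thm:spec}. Let $T^\pm$ be the first time at which $|\rho(X_t^\pm)-p_n|\le\delta\ell_n$, and let $T:=\max(T^+,T^-)$.

\begin{lem}\label{lem:relax}
With probability $1-O(e^{-K})$, for all $T^\pm\le t\le e^K$,
\[
\rho(X^\pm_t)-p_n=\pm\delta\ell_n\exp\{-(1+O(\delta))\lambda_n(t-T^\pm)\}+O(\Delta_n).
\]
\end{lem}

\begin{lem}\label{lem:enter}
At regular and special points, $T=O_P(1/\lambda_n)$. At a spinodal point with $q>p_*$ we have $T^-=O_P(1)$, and in the three cases of Theorem \ref{thm:spin}, respectively:
\begin{enumerate}
\item[(1)] $T^+/L_n\to1$ in probability;
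\item[(2)] $(\log T^+)/B_n\to1$ in probability;
\item[(3)] $T^+/n^{2/3}$ and its reciprocal are tight.
\end{enumerate}
If $q<p_*$, the same holds with $T^+$ and $T^-$ exchanged.
\end{lem}

\begin{prop}\label{prop:tv}
There is $C_1$, independent of $\delta$, such that for every sequence $t_0\le e^K/2$,
\[
d\big(t_0+(1+C_1\delta)t_n\big)\le\p(T>t_0)+o(1).
\]
\end{prop}

\noindent\textbf{\textit{Completing the proofs of the theorems.}}
At regular and special points, $T=o_P(t_n)$. At spinodal points $t_n=O(\log n)$, and in case (2) we have $B_n=o(K)$. All the upper bounds therefore follow from Lemma \ref{lem:enter} and Proposition \ref{prop:tv}, since $\delta$ can be taken arbitrarily small.

For the lower bounds, choose $t_0\le e^K/2$ with $\p(T>t_0)\to0$. At time $t_0+2t_n$ the law of $X^+$ is within $o(1)$ of $\mu$. By Lemma \ref{lem:relax}, there is then a constant $C$ with
\begin{equation}\label{stat}
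\mu(|\rho-p_n|\le C\Delta_n)\to1 .
\end{equation}
It follows that $d(t)\ge\p(T^\pm>t)-o(1)$, which completes the proof of Theorem \ref{thm:spin}.

At regular and special points, take $t=(1-C_2\delta)t_n$, with $C_2$ large and independent of $\delta$. Here $K=n^\delta$ and $\lambda_nt_n\ge\frac13\log n-O(1)$. Whether or not $T^+\le t$, Lemma \ref{lem:relax} gives, with probability tending to one,
\[
\rho(X_t^+)-p_n\ge\frac{n^{\delta}}{n\sqrt{\lambda_n}}\gg\Delta_n .
\]
By \eqref{stat}, $d(t)\to1$. This proves Theorems \ref{thm:reg} and \ref{thm:spec}.\qed

\section{The Drift of the Edge Density: Proof of Proposition \ref{prop:drift}}\label{sec:drift}

Following subgraph densities along the dynamics goes back to \cite{BBS}, and martingale methods for signed subgraph counts to Janson \cite{J}. The point here is that, after centering at the current density, the signed densities satisfy a triangular system whose diagonal is stable even at criticality.

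We write $\vee$ and $\triangle$ for the unrooted two-edge path and triangle. A nonempty pattern with two roots and one free vertex is called a \emph{pendant} if that vertex is joined to one root, and a \emph{cherry} if it is joined to both. Substituting $x=\rho+y$ in $\partial_eH$ gives
\begin{equation}\label{field}
\partial_eH=\Psi_n(\rho)+\sum_{S\in\mathcal S}c_S\,D_S(e),\qquad \Psi_n=\Psi+\frac{\Psi_1}n+O(n^{-2}).
\end{equation}
Here $\mathcal S$ is a finite set of nonempty patterns with two roots, and the bounded coefficients $c_S$ depend only on $\rho$ and $n$. The term $\Psi_1$ comes from the factors $n^{2-v_i}(n-2)\cdots(n-v_i+1)$. Counting subgraphs of the $G_i$ shows that, up to $O(1/n)$:
\begin{itemize}
\item each of the two pendants has coefficient $2w(\rho)$, and the cherry has coefficient $6\tau(\rho)$;
\item the coefficients of all $S$ whose edges form a copy of $\vee$ sum to $2w'(\rho)$, and those for $\triangle$ sum to $2\tau'(\rho)$.
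\end{itemize}
Put $\Theta:=\max_{S\in\mathcal S}\|D_S\|$ and $\bar P:=N^{-1}\sum_eP_e$, so that $\cL\rho=\bar P-\rho$. Below, $\sigma'$ and $\sigma''$ are evaluated at $\Psi(\rho)$ and the other coefficient functions at $\rho$. Set $\hat a:=2w\sigma'$, which agrees with $a$ at the zeros of $b$.

For an edge $e$ of a pattern $R$, let $R_e$ be obtained by making both ends of $e$ roots and deleting all edges between roots. It has $r(R)-1$ or $r(R)-2$ free vertices. Put $J_R:=\max_e\|D_{R_e}\|+N^{-1}$. For a pair $f$, let $\pi_f$ be the probability that some edge of $R$ is mapped onto $f$. Then $\sum_f\pi_f\le e(R)$. Also $\pi_f\lesssim n^{-1}$ if $f$ contains a root label, and $\pi_f\lesssim n^{-2}$ otherwise.

\begin{lem}\label{lem:system}
Let $R$ be a nonempty pattern, let $r=r(R)$, and fix $M\ge2$. Write $\Sigma_{>j}$ for a sum of $\|D_{R'}\|$ over a finite set, independent of $n$, of patterns with as many roots as $R$ and with $r(R')>j$.
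\begin{enumerate}
\item[(1)] Flipping $f$ changes $D_R$ by $O((\pi_f+N^{-1})J_R)$, and
\[
\cL D_R=-e(R)D_R+\sum_{e\in R}\big\langle y^{R\setminus e}(P_e-\bar P)\big\rangle+O(n^{-2}).
\]
\item[(2)] There is an integer $0\le j_R\le e(R)$ such that, with $\nu_R:=e(R)-j_R\hat a$,
\[
\cL D_R=-\nu_RD_R+O(\Sigma_{>r}+n^{-1}+\Theta^M).
\]
\item[(3)] If $R$ has no roots and $r\ge3$, then
\[
\cL D_R=-\nu_RD_R+\chi_R/n+O(\Sigma_{>r}+n^{-1}\Sigma_{>0}+n^{-2}+\Theta^M).
\]
Here $\nu_\vee=2(1-\hat a)$, $\chi_\vee=2\hat as$, $\nu_\triangle=3$, $\chi_\triangle=18\tau\sigma's^2$, and $\chi_R=0$ if $r\ge4$.
\item[(4)] Up to an error of the form in (3) with $r=3$,
\[
\bar P=\varphi+\sigma'\Big[\frac{\Psi_1}n+2w'D_\vee+2\tau'D_\triangle\Big]+\sigma''\Big[4w^2\Big(D_\vee+\frac sn\Big)+\frac{18\tau^2s^2}n\Big].
\]
\end{enumerate}
\end{lem}

\begin{proof}
Write $D_R=G(x,\rho(x))$, where $G(x,p):=\langle(x-p)^R\rangle$ is multilinear in $x$. Adding or removing $f$ changes $D_R$ by
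\begin{equation}\label{jump}
\pm\big(\partial_fG+N^{-1}\partial_pG\big)+O(N^{-1}\pi_f+N^{-2}),\qquad \partial_pG=-\sum_{e\in R}\langle y^{R\setminus e}\rangle .
\end{equation}
Conditioning on the images of the ends of $e$ gives $|\partial_fG|\lesssim\pi_fJ_R$ and $|\partial_pG|\lesssim J_R$. The rate of adding $f$ minus the rate of removing it is $P_f-x_f$. Since $(P_f-x_f)-(\bar P-\rho)=P_f-\bar P-y_f$, summing over $f$ proves (1).

Next, expand $\sigma$ about $\Psi_n(\rho)$ in \eqref{field}, with remainder $O(\Theta^M)$. The constant term cancels in $P_e-\bar P$. Up to the remainder, the summand in (1) is thus a finite combination, with bounded coefficients, of the differences
\begin{equation}\label{glue}
\Big\langle y^{R\setminus e}\prod_{j=1}^lD_{S_j}(e)\Big\rangle-\langle y^{R\setminus e}\rangle\cdot\frac1{2N}\sum_f\prod_{j=1}^lD_{S_j}(f),\qquad l\ge1,
\end{equation}
where $f$ runs over ordered pairs. The first term is an average over placements of the graph obtained by gluing $S_1,\dots,S_l$ to $R\setminus e$ at the ends of $e$. In the second term they are glued at two new free vertices instead. Vertices from different pieces may receive the same label. One such coincidence has probability $O(n^{-1})$, and more than one has probability $O(n^{-2})$. Given the coincidences, the placement is uniform and injective.

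Consider placements without coincidences. They give signed densities $D_{R'}$, after isolated free vertices are dropped. If both ends of $e$ are free and of degree one, the two terms in \eqref{glue} give the same $R'$ and cancel to leading order. Otherwise $R\setminus e$ keeps at least $r-1$ non-isolated free vertices. The second term adds at least two, so $r(R')>r$. The first term adds at least one. It has $r(R')=r$ only if $e$ has a free end of degree one, $l=1$, and $S_1$ is the pendant at the other end. In that case $R'=R$, with coefficient $\hat a+O(1/n)$. This proves (2), with $j_R$ the number of such edges.

For (3), the $O(1/n)$ corrections to the terms just considered contribute $O(n^{-1}\Sigma_{>0})$. In a placement with one coincidence, reduce repeated edges using $y_f^2=s+(1-2\rho)y_f$. The result is a combination of densities of nonempty patterns, unless every edge is doubled. That happens only if the two identified vertices have the same neighbors and together meet every edge. It is impossible in the second term of \eqref{glue}, whose graph has at least two components containing edges.

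In the first term, since $R\setminus e$ has an edge, one of the two identified vertices must belong to $R$. The other is a free vertex of some $S_j$, so their common neighbors are ends of $e$. Hence $l=1$, and $S_1$ and $R\setminus e$ are the same pendant or are both the cherry. Thus $R=\vee$ or $R=\triangle$. The coincidence has probability $1/(n-2)$, so each $e$ contributes $2w\sigma's/n$ or $6\tau\sigma's^2/n$, respectively, up to $O(n^{-2})$. This proves (3).

Finally, apply the same expansion to $\bar P$. The density of the unrooted single edge is zero, so the terms with $l\le1$ give $\varphi$ and the first bracket in (4). For $l\ge2$, a placement without coincidences has at least four non-isolated vertices, unless it consists of two pendants at the same root. One coincidence doubles every edge only if $l=2$ and $S_1=S_2$ is a pendant or the cherry. These terms give the second bracket.
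\end{proof}

\noindent\textbf{\textit{Completing the proof of Proposition \ref{prop:drift}.}}
Each bound below holds for all $t\le e^K$, outside an event of probability $O(e^{-K})$, and is deduced from finitely many earlier bounds. The \emph{noise} of a function $\psi$ means the largest oscillation of the martingale $\psi(X_t)-\int_0^t\cL\psi$ over a unit interval. We bound it by Lemma \ref{lem:mart}, stopping when an earlier bound fails, and taking a union bound over intervals and root labels.

At time zero $y=0$, so all densities of nonempty patterns vanish. In Steps 1--3 we work up to and including the first time $\zeta$ at which $\Theta>n^{-\gamma/2}$.

\emph{Step 1: damping.} Let $V(p):=\int_0^pb$. Then $\cL V(\rho)=b(\rho)^2+o(1)$, and the noise of $V(\rho)$ is $o(1)$. Hence $\int_{t'}^tb(\rho)^2\le C+o(1)(t-t')$. Since $\hat a\le\frac12$ at the zeros of $b$, we have $\hat a\le\frac34+Cb^2$ on $[0,1]$. As $\nu_R\ge e(R)(1-\hat a)$, it follows that
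\[
\int_{t'}^t\nu_R\ge\frac{t-t'}5-C\qquad(t'\le t).
\]
So Lemma \ref{lem:damp} applies to the equations in Lemma \ref{lem:system}.

\emph{Step 2: large patterns.} Suppose that $J_R\le J$. By Lemma \ref{lem:system}(1), the jumps of $D_R$ are $O(J/n)$ and its quadratic variation grows at rate $O(J^2/n)$. Its noise is therefore $O(Jn^{-\gamma})$. Conditioning on the ends of $e$ in the same lemma gives
\[
\cL D_R=-e(R)D_R+O(Jn^{-\gamma/2}+n^{-2}).
\]
Thus $\|D_R\|\lesssim Jn^{-\gamma/2}+n^{-2}$, and induction on $r(R)$ yields
\begin{equation}\label{large}
\|D_R\|\lesssim n^{-\gamma r(R)/4}+n^{-2}.
\end{equation}

\emph{Step 3: all patterns.} By \eqref{large}, $\|D_R\|\lesssim n^{-\gamma}$ when $r(R)\ge4$. Every pattern has noise $O(n^{-\gamma})$. Lemma \ref{lem:system}(2) with $M=2$ therefore extends this bound to $r(R)=3,2,1$ in turn. In particular $\Theta\lesssim n^{-\gamma}$, which forces $\zeta>e^K$. The bound on $P_e$ follows from \eqref{field}. From now on take $M\ge2/\gamma$.

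\emph{Step 4: unrooted patterns.} Suppose that all nonempty unrooted patterns have density $O(n^{-\theta})$, for some $\theta\in[0,1]$. Let $R$ be such a pattern, other than the single edge. The average of $D_{R_e}(z)^2$ over $z$ is, up to $O(1/n)$, the unrooted density of two copies of $R_e$ glued at their roots. So it is $O(n^{-\theta})$. By \eqref{jump}, the quadratic variation of $D_R$ grows at rate $O(n^{-2-\theta})$ and its jumps are $O(n^{-2})$. Its noise is thus $O(n^{-(1+\theta)/2-\gamma})$.

Now use Lemma \ref{lem:system}(2) and downward induction on $r(R)$, starting from \eqref{large} for $r(R)\ge8/\gamma$. This replaces $\theta$ by
\[
\min\{1,(1+\theta)/2+\gamma\}\ge\min\{1,\theta+\gamma\}.
\]
Starting at $\theta=0$, we reach $\theta=1$ after finitely many rounds, which proves part (1). The noise is now $O(n^{-1-\gamma})$. One more downward induction, using Lemma \ref{lem:system}(3), gives
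\begin{equation}\label{four}
|D_R|\lesssim n^{-1-\gamma}\qquad\text{for unrooted $R$ with }r(R)\ge4 .
\end{equation}
The errors in Lemma \ref{lem:system}(3) and (4) are therefore $O(n^{-1-\gamma})$. In particular, $\cL\rho=b(\rho)+O(1/n)$.

\emph{Step 5: near the multiple zero.} Suppose that $|\rho(X_t)-q|\le n^{-1/(2m)}$. Within distance $2n^{-1/(2m)}$ of $q$, both the drift and the noise of $\rho$ are $O(n^{-1/2})$. Following the path backwards from $t$, we see that $t>\log^2n$, and that $\rho$ varies by $O(n^{-1/2}\log^2n)=O(n^{-\gamma})$ during $[t-\log^2n,t]$. On this interval $\varphi(\rho)=\rho+O(n^{-1/2})$. So $\sigma'$, $\sigma''$ and $\hat a$ may be replaced by $s$, $s(1-2\rho)$ and $a$, with all coefficients frozen at time $t$. Lemmas \ref{lem:system}(3) and \ref{lem:damp} give
\[
D_\vee=\frac{as}{(1-a)n}+O(n^{-1-\gamma}),\qquad D_\triangle=\frac{6\tau s^3}n+O(n^{-1-\gamma}).
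\]
After substitution in Lemma \ref{lem:system}(4), the coefficient of $1/n$ is
\[
s\Big[\Psi_1+\frac{2asw'+4(1-2\rho)sw^2}{1-a}+12\tau\tau's^3+18(1-2\rho)\tau^2s^2\Big]=g(\rho).
\]
This proves part (2).\qed

\section{Passage Times: Proofs of Lemmas \ref{lem:relax} and \ref{lem:enter}}\label{sec:passage}

In this section the chains are stopped as soon as a bound in Proposition \ref{prop:drift} fails. Up to time $e^K$, this changes probabilities by $O(e^{-K})$.

\subsection{Proof of Lemma \ref{lem:relax}}

Put $\xi:=\rho-p_n$. While $|\xi|\le2\delta\ell_n$, Proposition \ref{prop:drift}(2) and \eqref{slope} give
\[
\cL\xi=-(1+O(\delta))\lambda_n\xi+O(\lambda_n\Delta_n).
\]
Indeed, $\lambda_n\Delta_n=n^{-1/2-\gamma}\sqrt{\lambda_n}$ dominates $n^{-1}$ if $p_*$ is simple, and dominates $n^{-1-\gamma}$ in any case. By Lemma \ref{lem:mart}, the martingale part of $\xi$ oscillates by $O(\Delta_n)$ on every interval of length $1/\lambda_n$. Lemma \ref{lem:damp}, with time measured in units of $1/\lambda_n$, gives the claimed formula until $|\xi|$ exceeds $2\delta\ell_n$. Since $\Delta_n=o(\ell_n)$, the formula shows that this does not happen.\qed

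\subsection{Proof of Lemma \ref{lem:enter}}

We treat $X^+$. The argument for $X^-$ is its reflection. Let $I:=[p_n+\delta\ell_n-N^{-1},1]$. On $I$ we have $|b|\gtrsim n^{-1/2}$, except within distance $n^{-1/(2m)}$ of $q$. So Proposition \ref{prop:drift}(2) implies
\begin{equation}\label{rel}
\cL\rho=b_n(\rho)+O\big(n^{-\gamma}(|b(\rho)|+n^{-1})\big)\qquad(\rho\in I).
\end{equation}
For a smooth function $U$, Taylor's formula gives
\begin{equation}\label{taylor}
\cL U(\rho)=U'(\rho)\,\cL\rho+\frac{\bar r}{2N}U''(\rho)+O\Big(N^{-2}\sup_{|p-\rho|\le1/N}|U'''(p)|\Big),
\end{equation}
where $\bar r\in[c_0,1]$ is the average flip rate. By Proposition \ref{prop:drift}(1), $\bar r=2s(q)+o(1)$ when $\rho=q+o(1)$.

\medskip\noindent\emph{Unobstructed passage.} Suppose that $\beta$ is regular, or special, or spinodal with $q<p_*$ or $\kappa>0$. Then $-b_n\gtrsim|b|+n^{-1}$ on $I$. Take $U(p):=\int_p^1dz/|b_n(z)|$. Uniformly on $I$,
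\[
|U'|\lesssim n,\qquad n^{-2}|U''|\lesssim\frac{|b'|+n^{-1}}{(1+n|b|)^2}=o(1).
\]
By \eqref{rel} and a first-order Taylor expansion, $\cL U(\rho)=1+o(1)$ before $T^+$. The martingale part of $U(\rho)$ has quadratic variation $O(t)$. With $L:=\int_I|b_n|^{-1}$, Doob's inequality gives $T^+=O_P(1)$ if $L$ is bounded, and $T^+/L\to1$ in probability if $L\to\infty$.

The substitution $p=q+x_nz$ shows that $L\lesssim nx_n\asymp1/\lambda_n$ at a special point. At a spinodal point with $q>p_*$ and $\kappa>0$, it gives
\[
L\sim\frac{nx_n}\kappa\int_{\mathbb R}\frac{dz}{1+z^m}=L_n .
\]
In the remaining unobstructed cases $L$ is bounded.

\medskip\noindent\emph{The case $q>p_*$, $\kappa<0$.} Put $z:=(p-q)/x_n$ and $\Lambda:=N|\kappa|x_n/(n\,s(q))$, so that $\Lambda\int_{-1}^1(1-z^m)\,dz\sim B_n$. If $U'=\pm e^{\Lambda G(z)}$ for a fixed smooth function $G$, then $|U''|\lesssim n|U'|$ and $|U'''|\lesssim n^2|U'|$ for bounded $z$. There \eqref{rel} and \eqref{taylor} give
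\begin{equation}\label{barrier}
\cL U(\rho)=U'(\rho)\,\frac{|\kappa|}n\,\big(1-z^m+G'(z)+o(1)\big).
\end{equation}

Fix a small $\eta>0$. For the upper bound, choose a non-increasing $G$ that is constant on each side outside $[-1-2\eta,1+2\eta]$, vanishes for large $z$, and satisfies
\[
G'\le-(1-z^m)_+-\eta\quad\text{for }|z|\le1+\eta,\qquad \sup G\le\int_{-1}^1(1-z^m)\,dz+O(\eta).
\]
Take $U'=e^{\Lambda G}\ge1$. For $|z|\le1+\eta$ we use \eqref{barrier}. Elsewhere on $I$ we have $\cL\rho\le-c_\eta/n$ and $U''\le0$. In both cases $\cL U(\rho)\le-c'_\eta/n$. The oscillation of $U$ is at most $e^{(1+O(\eta))B_n}$. Optional stopping and Markov's inequality now give $\log T^+\le(1+O(\eta))B_n$ with probability tending to one. Here we use $B_n=o(K)$.

For the lower bound, take $G(z):=\int_z^1(1-u^m-\eta)\,du$. Let $U(1)=0$ and $U'=-\chi(z)e^{\Lambda G(z)}$, where $\chi$ is a smooth cutoff with values in $[0,1]$, equal to $1$ for $z\le1+\eta$ and to $0$ for $z\ge1+2\eta$. By \eqref{barrier}, $\cL U\le0$ for $|z|\le1$. For $z\ge1$ we have $\cL U\le e^{O(\eta)\Lambda}$, since $|U'|$ obeys this bound there. Finally, $U\ge0$, and $U\ge e^{(1-O(\eta))B_n}$ for $z\le-1$. By optional stopping, the probability of reaching $z\le-1$ by time $t$ is at most $te^{-(1-O(\eta))B_n}$. Letting $\eta\to0$ proves (2).

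\medskip\noindent\emph{The case $q>p_*$, $\kappa=0$, $m=2$.} Now put $z:=n^{2/3}(p-q)$. Since $g(p)=O(|p-q|)$ and $\gamma>\frac13$, \eqref{rel} gives
\[
-C(1+z^2)\le n^{4/3}\cL\rho\le-c_1z^2+o(1)\qquad\text{on }I,
\]
with $c_1>0$. Take $U:=n^{2/3}\arctan(z+z_0)$ and write $h_0(z):=(1+(z+z_0)^2)^{-1}$. By \eqref{taylor},
\[
\cL U(\rho)\le h_0(z)(-c_1z^2+o(1))+\frac{\bar rn^2}{2N}h_0'(z).
\]
Fix $z_0$ large. For $z\le-z_0$ the first term dominates, because $|h_0'|\le h_0$. For $z\ge-z_0$ we have $h_0'\le0$, and $h_0'$ is bounded away from zero on $[-1,1]$. Also, $z^2h_0(z)$ is bounded away from zero for $|z|\ge1$. Thus $\cL U(\rho)\le-c_2<0$ on $I$, and optional stopping gives $T^+=O_P(n^{2/3})$.

Conversely, while $|z|\le1$, the drift and the quadratic variation rate of $z$ are $O(n^{-2/3})$. By Doob's inequality, after first reaching $z\le0$, the process leaves $[-1,1]$ within time $\theta n^{2/3}$ with probability $O(\theta)$ for small $\theta$. This proves (3).\qed

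\section{The Local Interaction Matrix: Proof of Proposition \ref{prop:tv}}\label{sec:local}

The local interaction matrix of \cite{M} has, in our setting, the entries $\partial_e\partial_fH(x)$. These are non-negative and vanish for $e=f$. They are $O(n^{-1})$ if $e$ and $f$ share a vertex, and $O(n^{-2})$ otherwise. We use the weighted version
\begin{equation}\label{A}
A_{ef}(x):=\partial_eP_f(x)=\sigma'(\partial_fH)\,\partial_e\partial_fH\,(1+O(n^{-1})).
\end{equation}
At every graph, the operator norm $\|A\|$ is bounded and $\sum_fA_{ef}^2\lesssim n^{-1}$. We write $|\cdot|$ for the Euclidean norm on $\mathbb R^N$, and $\Pi$ for the projection orthogonal to the constant vector $\one$.

\subsection{The Spectral Estimate}

\begin{lem}\label{lem:spec}
Let $x^-\le x\le x^+$, where $x^\pm$ satisfy Proposition \ref{prop:drift}(1) for a sufficiently large list of patterns. Put $\rho:=\rho(x)$ and $\Delta:=\rho(x^+)-\rho(x^-)$.
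\begin{enumerate}
\item[(1)] All row and column sums of $A(x)$ are within $C\Delta+O(n^{-\gamma})$ of $\varphi'(\rho)$, where $C$ depends only on the model.
\item[(2)] If $\Delta\lesssim n^{-\gamma}$, then $N^{-1}\one^\top A\one=\varphi'(\rho)+O(n^{-2\gamma})$, and
\[
F^\top AF\le(\hat a(\rho)+o(1))|F|^2\qquad\text{for all }F\perp\one .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The unsigned density $\langle x^R\rangle$ is increasing in $x$, and at $x^\pm$ it equals $\rho(x^\pm)^{e(R)}+O(n^{-\gamma})$. At $x$ it is therefore within $e(R)\Delta+O(n^{-\gamma})$ of $\rho^{e(R)}$. Expanding $y^R=(x-\rho)^R$ shows that, for nonempty $R$,
\begin{equation}\label{sandwich}
\|D_R(x)\|\le C_R\Delta+O(n^{-\gamma}).
\end{equation}
As in \eqref{field}, we can write
\begin{equation}\label{rows}
\sum_f\partial_e\partial_fH=\Psi'(\rho)+\sum_Sc_S'D_S(e)+O(n^{-1}),
\end{equation}
with a finite sum over nonempty patterns with two roots. Together with \eqref{field}, \eqref{A} and \eqref{sandwich}, this proves (1).

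Now let $\Delta\lesssim n^{-\gamma}$, and let $R$ be unrooted with at least two edges. Pass from $x^-$ to $x$ by at most $N\Delta$ flips. Every intermediate graph satisfies \eqref{sandwich}, so by Lemma \ref{lem:system}(1) each flip changes $D_R$ by $O(N^{-1}n^{-\gamma})$. Hence $D_R(x)=O(n^{-1}+n^{-2\gamma})=O(n^{-2\gamma})$.

Average the column sums of $A$, expanding them by \eqref{field} and \eqref{rows}. The terms linear in the $D_S$ average to unrooted densities, which are zero or $O(n^{-2\gamma})$. The remaining errors are also $O(n^{-2\gamma})$. This proves the first claim in (2).

For the second claim, expand the individual entries and use \eqref{sandwich}. Only the pairs inside $e\cup f$ are not averaged over, so for distinct vertices $i,j,i',j'$,
\[
nA_{ij,ij'}=\hat a+c'y_{jj'}+o(1),\qquad n^2A_{ij,i'j'}=c''+\sum_Bc_B\,y^B+o(1).
\]
Here $B$ runs over the nonempty sets of pairs joining $\{i,j\}$ to $\{i',j'\}$, and the coefficients are bounded functions of $\rho$. The $o(1)$ terms form a matrix with absolute row and column sums $o(1)$.

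On $\one^\perp$, the adjacency matrix of the line graph of $K_n$ has eigenvalues $n-4$ and $-2$. So the terms $\hat a$ and $c''$ contribute at most $(\hat a+O(n^{-1}))|F|^2$.

Every other term contains a factor that we may relabel as $y_{jj'}$. Regard $y$ and $F$ as symmetric $n\times n$ matrices with zero diagonal, and let $F_i$ be the $i$-th row of $F$. For fixed $i$ and $i'$, the sum over $j$ and $j'$ is a bilinear form in the matrix $y$, with the other factors absorbed into the two vectors. These terms are therefore at most a constant times
\[
\frac{\|y\|}n\sum_i|F_i|^2+\frac{\|y\|}{n^2}\sum_{i,i'}|F_i||F_{i'}|\lesssim\frac{\|y\|}n|F|^2 .
\]
By \eqref{sandwich} for the cherry, the absolute row sums of the matrix $y^2$ are $O(n^{2-\gamma})$. Hence $\|y\|=o(n)$, which completes the proof.
\end{proof}

\subsection{A Gradient Inequality}

We turn the spectral estimate into a total variation bound by the semigroup method of Bakry and \'Emery \cite{BE}. For curvature methods in the study of cutoff see Salez \cite{S}, and for their use with Gibbs measures under Dobrushin-type conditions see \cite{CCZ}. Here the curvature need only be positive at the graphs that the chain actually visits.

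Fix $\psi:\{0,1\}^N\to[0,1]$ and $u>0$. For $0\le t\le u$, put
\[
\psi_t:=e^{(u-t)\cL}\psi,\qquad F=\nabla\psi_t:=(\partial_e\psi_t)_e,\qquad Z:=\sum_{e,f}(\partial_e\partial_f\psi_t)^2,\qquad \cG:=\frac{\partial}{\partial t}+\cL .
\]

\begin{lem}\label{lem:boch}
At every graph, $\cG F=F-AF+E$ with $|E|^2\lesssim Z/n$. Moreover,
\[
\cG|F|^2\ge2\big(|F|^2-F^\top AF\big)-\frac Cn|F|^2+\frac{c_0}2Z,\qquad \cG|\Pi F|^2\ge2(\Pi F)^\top\cG F .
\]
\end{lem}

\begin{proof}
The discrete product rule gives
\[
\partial_e\cL\psi_t=\cL F_e-F_e+\sum_fA_{ef}\big(F_f+(1-2x_e)\partial_e\partial_f\psi_t\big).
\]
Since $\cG\psi_t=0$, this is the first identity, with $E_e=(2x_e-1)\sum_fA_{ef}\partial_e\partial_f\psi_t$. The bound on $E$ follows from the Cauchy--Schwarz inequality and $\sum_fA_{ef}^2\lesssim n^{-1}$. As all flip rates are at least $c_0$, every vector-valued function $Y$ satisfies
\[
\cG|Y|^2\ge2Y^\top\cG Y+c_0\sum_f|\partial_fY|^2 .
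\]
Apply this to $F$ and to $\Pi F$, and use $2|F||E|\le\frac{c_0}2Z+\frac Cn|F|^2$.
\end{proof}

\subsection{Completing the Proof of Proposition \ref{prop:tv}}

Let $\cE:=\{T\le t_0\}$. If $p_*$ is simple, put $t_1:=t_0$. At a special point, use Lemma \ref{lem:relax} to choose $t_1=t_0+(1+O(\delta))t_n$ such that $|\rho(X^\pm_t)-p_n|\lesssim\Delta_n$ for $t_1\le t\le e^K$ on $\cE$, outside an event of probability $O(e^{-K})$.

Fix an initial graph $x$, and let $\omega:=X^+_{t_1}-X^x_{t_1}$. Choose $\theta$ uniformly in $[0,1]$, and form $W_0$ from $X^x_{t_1}$ by adding each edge of $\omega$ independently with probability $\theta$. Integrating the derivative of the multilinear extension of $\psi_0$ along the segment from $X^x_{t_1}$ to $X^+_{t_1}$ gives
\begin{equation}\label{interp}
\big|\E\psi(X^+_{t_1+u})-\E\psi(X^x_{t_1+u})\big|\le\p(\cE^c)+\E\big[|\omega^\top\nabla\psi_0(W_0)|;\cE\big].
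\end{equation}
It suffices to find $u$, with $t_1+u\le t_0+(1+O(\delta))t_n$, for which the last term is $o(1)$ uniformly in $x$ and $\psi$.

Run a chain $W_t$ from $W_0$ in the same coupling, so that $X^-_{t_1+t}\le W_t\le X^+_{t_1+t}$. Put
\[
\Gamma(t):=\E\big[|\nabla\psi_t(W_t)|^2;\cE\big],\qquad\Gamma^\perp(t):=\E\big[|\Pi\nabla\psi_t(W_t)|^2;\cE\big].
\]
We call a quantity \emph{negligible} if it is smaller than every power of $1/n$. Since $|F|^2\le N$ and $\|A\|\lesssim1$, the exceptional events in Proposition \ref{prop:drift} and Lemma \ref{lem:relax} contribute negligible terms below. Outside these events, Lemma \ref{lem:spec} applies to $W_t$.

From $\cG\psi_t^2\ge c_0|F|^2$ we get $\int_0^u\Gamma\le1/c_0$. Consequently, if $\Gamma'\ge\lambda\Gamma$ up to a negligible term, for some $\lambda\ge1/n$, then
\begin{equation}\label{reverse}
\Gamma(t)\lesssim\frac{\lambda}{e^{\lambda(u-t)}-1}+\text{negligible}\qquad(0\le t<u).
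\end{equation}

\medskip\noindent\emph{Case 1: $p_*$ is simple.} On $\cE$, the densities of $X^\pm$ stay within $2\delta$ of $p_*$. The matrix $A$ is non-negative, so Lemma \ref{lem:spec}(1) gives $\|A(W_t)\|\le1-\lambda_n+O(\delta)$. By Lemma \ref{lem:boch}, \eqref{reverse} holds with $\lambda=2\lambda_n-O(\delta)$. The last term in \eqref{interp} is at most $(N\Gamma(0))^{1/2}$. It tends to zero for $u=(1+C_1\delta)t_n$, if $C_1$ is large enough.

\medskip\noindent\emph{Case 2: $\beta$ is special.} For small $\delta$ we have
\[
n^{-2\gamma}\le\Delta_n\le n^{-\gamma},\qquad n^{-2\gamma}=o(\lambda_n).
\]
At $W_t$, we have $\varphi'(\rho)=1-(1+O(\delta))\lambda_n$ by \eqref{slope}, and $\hat a(\rho)\le\frac12+o(1)$. Write $F=F^\parallel+\Pi F$. Lemma \ref{lem:spec} gives
\begin{align*}
F^\top AF&\le\big(\varphi'(\rho)+Cn^{-2\gamma}\big)|F^\parallel|^2+Cn^{-\gamma}|F^\parallel||\Pi F|+\big(\tfrac12+o(1)\big)|\Pi F|^2\\
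&\le\big(\varphi'(\rho)+C'n^{-2\gamma}\big)|F|^2 .
\end{align*}
Thus the error in the row sums enters only through its square. Lemmas \ref{lem:spec} and \ref{lem:boch} now yield
\begin{equation}\label{two}
\cG|F|^2\ge\lambda_n|F|^2+\frac{c_0}2Z,\qquad \cG|\Pi F|^2\ge\frac12|\Pi F|^2-Cn^{-2\gamma}|F|^2-\frac CnZ .
\end{equation}

Take $u:=4\lambda_n^{-1}\log K=O(\delta)t_n$. The first inequality in \eqref{two} and \eqref{reverse} give
\[
\Gamma_*:=\max_{t\le u/2}\Gamma(t)\lesssim\lambda_nK^{-2}.
\]
Let $\widehat\Gamma:=\Gamma^\perp+C_3\Gamma/n$, with $C_3$ large enough that the terms in $Z$ in \eqref{two} have a non-negative sum. Up to a negligible term, $\widehat\Gamma'\ge\frac12\widehat\Gamma-Cn^{-2\gamma}\Gamma$. Integrate this over $[0,u/2]$. Since $Ne^{-u/4}$ is negligible,
\[
\Gamma^\perp(0)\lesssim n^{-2\gamma}\Gamma_*+\text{negligible}.
\]
Finally, on $\cE$ and outside the exceptional events, $\omega$ has $O(N\Delta_n)$ non-zero entries. Hence
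\[
|\omega^\top F|\lesssim\sqrt N\,\Delta_n|F|+\sqrt{N\Delta_n}\,|\Pi F| .
\]
Since $n^{-\gamma}\le\sqrt{\Delta_n}$, the last term in \eqref{interp} is at most
\[
Cn\Delta_n\sqrt{\Gamma_*}+o(1)\lesssim K^{-1/2}+o(1)=o(1).
\]
This completes the proof.\qed

\appendix
\section{Technical Lemmas}

The first lemma is Freedman's inequality \cite{F} in its continuous-time form \cite[Lemma 2.1]{vdG}.

\begin{lem}\label{lem:mart}
Let $M$ be a martingale with $M_0=0$, jumps at most $B$ in absolute value, and predictable quadratic variation at most $V$ on $[0,t]$. For a universal constant $C$ and every $K\ge1$,
\[
\p\Big(\sup_{t'\le t}|M_{t'}|>C(\sqrt{VK}+BK)\Big)\le2e^{-3K}.
\]
\end{lem}

\begin{lem}\label{lem:damp}
Suppose that $dD_t=(-\nu(t)D_t+O(\eta))\,dt+dM_t$, where $M$ has finite variation and oscillates by $O(\eta)$ on each unit interval. Assume that $|\nu|\le C$, and that $\int_{t'}^t\nu\ge c_1(t-t')-C$ for all $t'\le t$, with $c_1>0$. Then, uniformly in $t$,
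\[
D_t=D_0\exp\Big(-\int_0^t\nu\Big)+O(\eta).
\]
\end{lem}

\begin{proof}
By variation of constants, the error is the integral of $\exp(-\int_{t'}^t\nu)$ against $O(\eta)\,dt'+dM_{t'}$. Integration by parts bounds the contribution of $[j,j+1]\cap[0,t]$ by $O(\eta e^{-c_1(t-j)})$. Summing over $j$ proves the lemma.
\end{proof}

\end{document}
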